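\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\wW}{\mathcal{W}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\jJ}{\mathcal{J}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Z}{\mathbb{Z}}
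\newcommand{\C}{\mathbb{C}^{\ast}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\DT}{\mathcal{DT}}
\newcommand{\Ssg}{\operatorname{Supp}^{\mathrm{sg}}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Grad}{Grad}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Num}{Num}

\title[Duality of DT categories]{$\mathrm{SL}_2(\mathbb{Z})$-duality and $\chi$-independence of Donaldson-Thomas categories for local surfaces}
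\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove categorical $\chi$-independence for every local surface and every curve class. The $\C$-equivariant and $\Z/2$-periodic Donaldson-Thomas categories of one dimensional stable sheaves are independent of the Euler characteristic, as long as it is coprime to the degree. More generally, the quasi-BPS categories of one dimensional sheaves depend only on the $\mathrm{SL}_2(\Z)$-orbit of the pair formed by the stability parameter and the weight parameter. The equivalences are built from top exterior powers of Hecke operators, and the main step is a vanishing theorem for the higher exterior powers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $S$ be a smooth projective complex surface and let $X=\mathrm{Tot}_S(\omega_S)$ be the associated Calabi-Yau 3-fold. Fix an effective curve class $\beta\neq 0$, an integer $\chi$ and a stability condition $\sigma$. Let $M_X^{\sigma}(\beta,\chi)$ be the moduli space of compactly supported one dimensional $\sigma$-stable sheaves on $X$ with these invariants. When there are no strictly semistable sheaves, Toda~\cite{T1,T2} attached to it the Donaldson-Thomas categories
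\[
\DT^{\star}(M_X^{\sigma}(\beta,\chi)),\qquad \star\in\{\C,\Z/2\}.
\]
They are singular support quotients of derived categories of moduli stacks of sheaves on $S$, and locally they are categories of matrix factorizations.

These categories are meant to categorify Gopakumar-Vafa invariants, so they should depend on $\beta$ alone. Independence of $\sigma$ is~\cite[Conjecture~5.3]{T2}. Independence of $\chi$ is a deeper question, because no wall-crossing changes $\chi$. In cohomology, $\chi$-independence theorems were proved for toric del Pezzo surfaces~\cite{MS}, local curves~\cite{KK} and symplectic surfaces~\cite{DHKSV}. For categories, one expects a Langlands-type duality of \emph{quasi-BPS categories} which exchanges $\chi$ with the weight of the scalar automorphisms. It was conjectured by P\u{a}durariu and Toda for Higgs bundles~\cite{PT2} (see also~\cite{PT1} for K3 surfaces), and by Toda for surfaces~\cite{T7}.

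Over integral curves the duality is Arinkin's autoduality of compactified Jacobians~\cite{Ar}. There are extensions to reduced curves~\cite{MRV,T4,T5}, and a proof for rank two Higgs bundles with a sufficiently positive twist is announced in~\cite{T7}. In this paper we treat all curves on all projective surfaces.

\subsection{Categorical $\chi$-independence}
Let $\Num(S)$ be the lattice of numerical divisor classes. We set
\[
\kappa(\beta)=-\tfrac12\beta\cdot(\beta+K_S),\qquad
d_{\beta}=\gcd\{L\cdot\beta : L\in\Num(S)\}.
\]

\begin{thm}\emph{(Theorem~\ref{thm:chi})}\label{intro:chi}
Let $S$ and $\beta$ be arbitrary. If $\chi,\chi'$ are coprime to $d_\beta$ and $\sigma,\sigma'$ are generic, there are equivalences
\[
\DT^{\star}(M_X^{\sigma}(\beta,\chi))\simeq\DT^{\star}(M_X^{\sigma'}(\beta,\chi')),
\qquad \star\in\{\C,\Z/2\}.
\]
\end{thm}

There is no assumption on $K_S$. The curves may be non-reduced, the moduli stacks may be obstructed, and a stable sheaf on $X$ may become unstable on $S$. No idempotent completion is needed.

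\subsection{Duality of quasi-BPS categories}
Theorem~\ref{intro:chi} follows from a result which allows strictly semistable sheaves. Take $a,b\in\Num(S)_{\mathbb{R}}$ with $a\cdot\beta,\ b\cdot\beta\in\Z$. The class $a$ defines a stability condition on sheaves with $\chi=a\cdot\beta$. The class $b$ defines a weight window of central weight $w=\kappa(\beta)-b\cdot\beta$. The objects of the DT category of the $a$-semistable stack which lie in this window form the quasi-BPS category $\bT^{\star}_{\beta}(a,b)$; see Definition~\ref{def:cats} and Subsection~\ref{subsec:Z2}.

\begin{thm}\emph{(Theorem~\ref{thm:main})}\label{intro:main}
For every $\left(\begin{smallmatrix}p&q\\ r&s\end{smallmatrix}\right)\in\mathrm{SL}_2(\Z)$ and $L,L'\in\Num(S)$, there are equivalences
\[
\bT^{\star}_{\beta}(a,b)\simeq\bT^{\star}_{\beta}(pa+qb+L,\ ra+sb+L'),
\qquad \star\in\{\C,\Z/2\}.
\]
\end{thm}

In particular $\bT^{\star}_\beta(a,b)\simeq\bT^{\star}_\beta(b,-a-\beta-K_S)$. On the pair (Euler characteristic, weight) this is the exchange
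\[
(w,\ \kappa(\beta)-\chi)\longleftrightarrow(\chi,\ w-\kappa(\beta)).
\]
For $-K_S$ nef and generic stability conditions, the two sides are the quasi-BPS categories whose equivalence is predicted in~\cite[Conjecture~1.3]{T7}. That conjecture also asks for an equivalence of two larger categories containing them, linear over the space of curves. We do not prove this larger statement.

\subsection{Exterior powers of Hecke operators}
One unipotent generator of $\mathrm{SL}_2(\Z)$ acts by the determinant of cohomology, and the problem is to construct the other. Let $e(L)$ be the Hecke operator which modifies a sheaf at a point of $S$ and integrates over that point against a line bundle $L$. On the Jacobian of a smooth curve, the Fourier transform turns $e(L)$ into the tensor product with a Picard bundle. Its determinant is a theta bundle. So the top exterior power of $e(L)$ is the second generator in Mukai's action~\cite{Mu}.

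This description makes sense without a Poincar\'e sheaf. Ginzburg's theorem on the isospectral commuting variety~\cite{Gi} lets us define the exterior powers $\sH_N^+(L)$ and the symmetric powers $\sH_N^-(L)$ of $e(L)$ on any surface. They act on the categories $\lL_b$ cut out by the window $b$ on the stacks of all pure sheaves. The main step is the following analogue of the vanishing theorem in geometric Langlands theory~\cite{FGV,Ga}.

\begin{thm}\emph{(Theorem~\ref{thm:vanish})}
If $\pm L$ is sufficiently positive, then $\sH_N^{\pm}(L)$ is zero on $\lL_b$ for all $N>\pm(b+L)\cdot\beta$.
\end{thm}

We prove it by following highest weights along the degeneration of a sheaf to a direct sum of sheaves on integral curves. Now let $D\subset S$ be a smooth curve of large degree. The Koszul resolution of $\oO_D$ filters the twist by $\oO_S(D)$, up to a line bundle, by compositions of operators $\sH^+$ and $\sH^-$. The vanishing theorem kills all of these compositions but one. Hence the top exterior power is invertible.

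\subsection{Related works}
The categories $\lL_b$ and the action of Hecke operators on them come from the theory of limit categories~\cite{PT3,T6,T7}. To pass from them to semistable sheaves on $X$ we need a window theorem (Theorem~\ref{thm:window}). It follows the pattern of~\cite{HL1,HLS,SV} and especially~\cite{T3}. We give a proof because~\cite{T3} assumes a good moduli space for the stack of sheaves on $S$, and~\cite{T7} assumes that $-K_S$ is nef. The Hecke eigenproperty of Arinkin's sheaf, used in Subsection~\ref{subsec:integral}, appears in~\cite[Theorem~4.21]{Gr}. We derive the form that we need from the McKay correspondence.

\subsection{Notation and convention}
We work over $\mathbb{C}$. Functors and fiber products are derived, and categories are taken with their dg-enhancements. Unless called classical, moduli stacks are derived. They are locally of the form $[Q/G]$, with $Q$ quasi-projective and $G$ reductive acting linearly. We write $D^b(\fM)$ for the complexes with coherent cohomologies which are bounded on each quasi-compact open substack, and $\bD$ for the dual with respect to $\oO_{\fM}$. An \emph{extension} of some objects means a finite iterated extension.

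For a virtual representation $R$ of a torus and a cocharacter $\nu$, we write $R^{\nu<0}$ for the part of negative weight, and similarly for other inequalities. We write $\langle\nu,R\rangle$ for the sum of the weights and $|R|(\nu)$ for the sum of their absolute values, both with virtual multiplicities. The \emph{support} of a pure one dimensional sheaf on $S$ is its Fitting support. A \emph{summand} of $\beta$ is a non-zero effective class $\beta'$ such that $\beta-\beta'$ is effective or zero. There are finitely many summands.

\section{Constant terms and singular supports}
In this section, we define the highest weight of a coherent complex at a point of the $(-1)$-shifted cotangent, and study its functoriality.

\subsection{Review of singular supports}
Let $\fM$ be quasi-smooth and set $\Sing(\fM)=t_0(\Omega_{\fM}[-1])$. Its points are pairs $z=(x,\xi)$ with $\xi\in H^{-1}(\mathbb{L}_{\fM}|_x)$. Each $A\in D^b(\fM)$ has a closed conical singular support $\Ssg(A)\subset\Sing(\fM)$, with the following properties~\cite[Sections~4, 7, 8]{AG}.
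\begin{enumerate}
\item[(S1)] It is preserved by $\bD$, and is not enlarged by tensoring with a perfect complex.
\item[(S2)] If $g$ is quasi-smooth, every point of $\Ssg(g^*A)$ is the pull-back of a point of $\Ssg(A)$.
\item[(S3)] If $f$ is projective and $(x,\xi)\in\Ssg(f_*B)$, then $(x',f^*\xi)\in\Ssg(B)$ for some $x'$ over $x$.
\end{enumerate}

Let $T$ be a torus mapping to $\Aut(x)$. Write a neighborhood of $x$ as $[Q/G]$, put $\fg=\mathrm{Lie}(G)$, and lift $x$ to $y\in Q$. Then $y$ has an invariant affine neighborhood $\fU$ which is the derived zero locus of an equivariant map $s\colon Y\to V$. Here $Y$ is a smooth affine $T$-scheme and $V$ is a representation. We call this a \emph{chart}. We may take it \emph{minimal}, that is, with $ds|_y=0$. The tangent complex at $x$ has class $T_yY-V-\fg$.

Represent $A|_{\fU}$ by an equivariant dg-module which is a bounded complex of vector bundles on $Y$. Its Koszul dual is a factorization $\pP_A$ of the function $\langle s,-\rangle$ on $Y\times V^{\vee}$. The fiber of $\pP_A$ at $(y,\xi)$ is the $\Z/2$-graded complex $(A|_y,d+\xi)$. By~\cite[Proposition~2.5]{T2} and Nakayama's lemma, this fiber has non-zero cohomology if and only if $z=(x,\xi)$ lies in $\Ssg(A)$. When $T$ fixes $\xi$, we denote by $\wt(A,z)$ the finite set of $T$-weights of this cohomology.

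\subsection{Constant terms}
Consider the stacks of graded and filtered points
\[
\Grad(\fM)\xleftarrow{\ q\ }\Filt(\fM)\xrightarrow{\ p\ }\fM.
\]
For $[Q/G]$ and a cocharacter $\nu$, they are $[Q^0/G^{\nu=0}]$ and $[Q^+/G^{\nu\ge0}]$, where $Q^0$ and $Q^+$ are the derived fixed and attracting loci. Functions on $Q^+$ have non-positive weights. A perfect complex on $\Filt(\fM)$ is, on each component, an extension of the pull-backs of the weight parts of its restriction to $\Grad(\fM)$; see~\cite[Section~1]{HL2}.

A point of $\Sing(\Grad(\fM))$ is a point $z\in\Sing(\fM)$ with a cocharacter $\nu$ of $\Aut(z)$. We set
\[
\CT(A)=q_*p^!A=\bigoplus_{m\in\Z}\CT_m(A),\qquad
\deg_\nu(A,z)=\max\{m:(z,\nu)\in\Ssg(\CT_m(A))\}.
\]
Here $m$ is the weight of the canonical $\C$-action, and $\max\emptyset=-\infty$. We say that $\CT(A)$ has \emph{leading term $A'$ in weight $m$} if $\CT_m(A)=A'$ and $\CT_{m'}(A)=0$ for $m'>m$. We allow $A'=0$. The functor $\CT$ commutes with external products and with restriction to open substacks.

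\begin{lem}\label{lem:chart}
Each $\CT_m(A)$ is coherent. For a cocharacter $\nu$ of $T$ and any chart,
\begin{equation}\label{eq:deg}
\deg_\nu(A,z)=\max_{\mu\in\wt(A,z)}\langle\nu,\mu\rangle+\langle\nu,(T_yY-\fg)^{\nu<0}\rangle.
\end{equation}
For $m=\deg_\nu(A,(x,0))$, the object $\CT_m(A)$ is, near $y$, the highest non-zero weight part of $A|_{Y^0}$ tensored with a shifted line bundle with fiber $\det(T_yY-\fg)^{\nu<0}$.
\end{lem}

\begin{proof}
Write $A|_{Y^0}=\bigoplus_jA_j$ according to weights. Each $A_j$ is a coherent module over $\oO_{\fU^0}$. Its Koszul dual is the weight $j$ part of the restriction of $\pP_A$ to the fixed locus.

The negative weight components of $s$ vanish on $Y^+$, so
\[
\fU\times_YY^+=\fU^+\times\Spec\Sym((V^{\nu<0})^{\vee}[1]).
\]
Hence $\CT(A)|_{\fU^0}$ is computed as follows. Restrict $A$ to $Y^+$ and tensor with a shift $\Delta$ of $\det N_{Y^+/Y}\otimes\det(\fg^{\nu<0})^{-1}$. Then apply $\RHom(\mathbb{C},-)$ over the above exterior algebra, and take the cohomology of the Lie algebra $\fg^{\nu>0}$. The result has a filtration with associated graded
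\[
A|_{Y^0}\otimes\Delta\otimes\Sym\bigl(N^{\vee}_{Y^0/Y^+}\oplus V^{\nu<0}[-2]\oplus(\fg^{\nu>0})^{\vee}[-1]\bigr).
\]
All generators of the symmetric algebra have negative weight. So $\CT_m(A)$ is an extension of the object $A_j\otimes\Delta$ of weight $m$ and of objects $A_{j'}$, with $j'>j$, tensored with shifted vector bundles. All the assertions follow.
\end{proof}

In particular $\deg_\nu(A,z)=-\infty$ for $z\notin\Ssg(A)$. The degree is upper semicontinuous in $(z,\nu)$, and it does not decrease if $\xi$ is replaced by $0$. Put $\eta(\nu)=-\langle\nu,(T_yY-V-\fg)^{\nu<0}\rangle$. By duality for $\fU\subset Y$, the weights of $\bD A$ are $-\mu-\det V$ for $\mu\in\wt(A,z)$. So (\ref{eq:deg}) gives
\begin{equation}\label{eq:dual}
\deg_\nu(\bD A,z)+\eta(\nu)=\deg_{-\nu}(A,z)+\eta(-\nu).
\end{equation}

\subsection{Functoriality}
For a morphism $f$, we denote by $f^0$ and $f^+$ the induced morphisms of $\Grad$ and $\Filt$.

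\begin{lem}\label{lem:funct}
Let $\fM,\fM'$ be quasi-smooth.

(i) Let $f\colon\fM'\to\fM$ be projective and $B\in D^b(\fM')$. Locally on $\Grad(\fM)$, the object $\CT_m(f_*B)$ is an extension of the following objects, for each component of $\Grad(\fM')$: one copy of $f^0_*\CT_m(B)$, and objects $f^0_*(\CT_{m'}(B)\otimes N')$ with $m'>m$ and $N'$ perfect.

(ii) Let $g\colon\fM'\to\fM$ be an open substack of the total space of a perfect complex $\kK$ of amplitude $[-1,1]$. Suppose that, over an open substack of $\Grad(\fM)$, the negative weight part $\kK^{<0}$ has each of its weight parts of rank zero, and $\CT(A)$ has leading term $A'$ in weight $m$. Then over this substack $\CT(g^*A)$ has leading term $g^{0*}(A'\otimes\det\kK^{<0})$ in weight $m$.
\end{lem}

\begin{proof}
(i) By base change, $\CT(f_*B)$ is the push-forward of the $!$-pull-back of $B$ to $W=\fM'\times_{\fM}\Filt(\fM)$. As $f$ is projective, the components of $\Filt(\fM')$ form the Bia{\l}ynicki-Birula stratification of $W$. It is ordered by the weights of a relatively ample line bundle. We filter by local cohomology along the strata.

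For a closed immersion $\iota$ with perfect normal complex $N$, local cohomology has an exhaustive increasing filtration with graded pieces $\iota_*(\iota^!(-)\otimes\Sym^rN)$, $r\ge0$. This is the filtration by infinitesimal neighborhoods~\cite[Chapter~9, Section~5]{GR}. For our strata, $N$ is the negative weight part of the tangent complex of $f$. So $\Sym^rN$ is an extension of pull-backs of perfect complexes on $\Grad(\fM')$ of weights at most $-r$. Now apply the projection formula. Only finitely many $r$ contribute to a given weight, since the weights of $\CT(B)$ are locally bounded above.

(ii) The morphism $g^+$ is open in the total space of $\kK^{\ge0}$. The dualizing complexes of $g$ and $g^+$ are the shifted determinants of $\kK^{\vee}$ and $(\kK^{\ge0})^{\vee}$. Comparing $*$-pull-backs with $!$-pull-backs, we get
\[
p^!g^*A\cong g^{+*}(p^!A\otimes q^*\det\kK^{<0}).
\]
On affine attracting loci, $g^{+*}$ is an extension of scalars between non-positively graded algebras. It preserves an upper bound on weights, and it acts by $g^{0*}$ in the highest weight. Taking the cohomology of $\fg^{\nu>0}$ does not change the highest weight part.
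\end{proof}

\section{Quasi-BPS categories and the window theorem}\label{sec:window}
In this section, we define quasi-BPS categories of local surfaces and embed them into derived categories of stacks of pure sheaves on $S$.

\subsection{Moduli stacks and DT categories}
Let $\overline{\fM}(\beta,\chi)$ be the stack of sheaves on $S$ of dimension at most one and class $(\beta,\chi)$. Let $\fM=\fM(\beta,\chi)$ be the open substack of pure sheaves, and let $\fM(\beta)$ be the union over all $\chi$. These stacks are quasi-smooth. The stack $\nN=\Sing(\fM)$ classifies pairs $(E,\theta)$ with $\theta\colon E\to E\otimes\omega_S$, that is, pure compactly supported sheaves on $X$.

For a conical open substack $\uU\subset\nN$, let $\DT(\uU)$ be the Verdier quotient of $D^b(\fM)$ by the objects whose singular support is disjoint from $\uU$. Restriction to an open substack is a Verdier localization; see~\cite[Lemma~3.2.9]{T1}, applied successively along an exhaustion by quasi-compact opens. So we may replace $\fM$ by any open substack of $\overline{\fM}$ containing the image of $\uU$. For quasi-compact $\uU$ we recover the $\C$-equivariant DT category of~\cite{T1}.

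Fix $a,b\in\Num(S)_{\mathbb{R}}$ with $a\cdot\beta=\chi$ and $b\cdot\beta\in\Z$. A point $(E,\theta)$ is \emph{$a$-semistable} if $\chi(E')\le a\cdot[E']$ for all $\theta$-invariant $E'\subset E$. These points form a quasi-compact open substack $\nN^a$. The $\sigma$-semistability of~\cite{T2}, for $\sigma=B+iH$, is the case $a=B+tH$, with $t$ determined by $a\cdot\beta=\chi$.

Let $z=\bigoplus_{i=1}^k(E_i,\theta_i)$, with $E_i$ of class $(\beta_i,\chi_i)$. Let $\nu$ act on $E_i$ with weight $\nu_i$, where $\nu_1\ge\dots\ge\nu_k$. The corresponding filtrations have $E_1$ as a subsheaf. The complex $\RHom(E_i,E_j)[1]$ has rank $\beta_i\cdot\beta_j$ and weight $\nu_j-\nu_i$. Hence the class of the tangent complex is self-dual, and
\[
\eta(\nu)=\eta(-\nu)=\sum_{i<j}(\nu_i-\nu_j)\beta_i\cdot\beta_j.
\]
With $\beta_{>i}=\sum_{j>i}\beta_j$, we define
\begin{align*}
\ell_a(\nu)&=\sum_i\nu_i(\chi_i-a\cdot\beta_i),\\
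m_b(\nu)&=\sum_i\nu_i\bigl(\kappa(\beta_i)-(b+\beta_{>i})\cdot\beta_i\bigr)
=-\frac{\eta(\nu)}2-\sum_i\nu_i\Bigl(b+\frac{\beta+K_S}2\Bigr)\cdot\beta_i,\\
\ex_\nu(A,z)&=\deg_\nu(A,z)-m_b(\nu).
\end{align*}
Note that $m_b(\nu)$ does not depend on the $\chi_i$. In a chart, put $R=T_yY+V^{\vee}-\fg$, which is self-dual. Then (\ref{eq:deg}) becomes
\begin{equation}\label{eq:ex}
\ex_\nu(A,z)=\max_{\mu\in\wt(A,z)}\langle\nu,\mu\rangle-\tfrac14|R|(\nu)+(\text{a linear function of }\nu).
\end{equation}

\begin{defi}\label{def:cats}
Let $\lL_b(\uU)\subset\DT(\uU)$ consist of the objects with $\ex_\nu(A,z)\le0$ for all $z\in\uU$ and all cocharacters $\nu$ of $\Aut(z)$. Let $\wW_{a,b}(\uU)\subset\lL_b(\uU)$ consist of those for which the inequality is strict whenever $\ell_a(\nu)>0$. We set
\[
\lL_b(\beta,\chi)=\lL_b(\nN),\qquad \wW(a,b)=\wW_{a,b}(\nN),\qquad \bT^{\C}_\beta(a,b)=\lL_b(\nN^a).
\]
\end{defi}

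The scalar cocharacters force these objects to have weight $w=\kappa(\beta)-b\cdot\beta$. If all points of $\nN^a$ are stable, there is no other condition, so $\bT^{\C}_\beta(a,b)$ is the whole weight $w$ part of $\DT(\nN^a)$. In general $\ell_a$ vanishes on $\nN^a$, so $\bT^{\C}_\beta(a,b)=\wW_{a,b}(\nN^a)$. By (\ref{eq:deg}), the inequalities defining $\lL_b$ are the weight conditions of~\cite[Section~2.2]{T7}.

For $\uU=\nN$ it is enough to test the points with $\theta=0$. At $E=\bigoplus_{i=1}^kE_i$, take a minimal chart for $T=(\C)^k$. Then $V=\Ext^2(E,E)$ and $T_yY-\fg=\Ext^1(E,E)-\Hom(E,E)$. Let $\gamma$ be the determinant character of $\sum_{i<j}(\Ext^1(E_i,E_j)-\Hom(E_i,E_j))$. We call the elements of $\wt(A,(E,0))+\gamma\subset\Z^k$ the \emph{ordered weights} of $A$. For every weakly decreasing $\nu$,
\begin{equation}\label{eq:ordered}
\deg_\nu(A,(E,0))=\max\Bigl\{\sum_i\nu_iw_i:(w_1,\dots,w_k)\text{ is an ordered weight}\Bigr\}.
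\end{equation}
Modulo scalars, such a $\nu$ is a non-negative combination of the cocharacters $(1,\dots,1,0,\dots,0)$. So for objects of weight $w$, the conditions defining $\lL_b(\beta,\chi)$ and $\wW(a,b)$ need only be checked for $k=2$ and $\nu=(1,0)$.

\subsection{Removing a Harder-Narasimhan stratum}
Fix an ample divisor $H$. We stratify $\nN$ by the Harder-Narasimhan (HN) types of sheaves on $X$ for the slope $(\chi(E)-a\cdot[E])/(H\cdot[E])$. Enumerate the types by non-decreasing area of the HN polygon. The unions of initial strata form an exhaustion
\[
\nN^a=\uU_0\subset\uU_1\subset\cdots
\]
by quasi-compact conical open substacks, where $\nN^a$ may be empty.

Fix $\uU=\uU_\alpha$ with $\alpha>0$. Its closed stratum $\sS=\uU_\alpha\setminus\uU_{\alpha-1}$ has some type $(v_1,\dots,v_k)$. A sheaf with a filtration of this type has its HN polygon on or above the polygon of the type, with equality only for the HN filtration. Therefore
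\begin{equation}\label{eq:unique}
\text{a filtration of type $(v_1,\dots,v_k)$ of a point of $\uU$ is its HN filtration.}
\end{equation}
Choose integers $\lambda_1>\dots>\lambda_k$, so that $\ell_a(\lambda)>0$. They identify $\prod_i\overline{\fM}(v_i)$ with a union of components of $\Grad(\overline{\fM})$. Let $\zZ\subset\Sing(\prod_i\overline{\fM}(v_i))$ be the product of the semistable loci. We regard its points as points of $\sS$ by direct sum. On these components $q$ is quasi-smooth and $p$ is projective. The Hall product $\Eis=p_*q^*$ of~\cite{PS}, restricted to objects of $\lambda$-weight $j$, is left adjoint to $\CT_j$.

\begin{lem}\label{lem:eis}
This adjunction descends to $\DT(\zZ)$ and $\DT(\uU)$, and the image of $\Eis$ is supported on $\sS$. If $B$ has weight $j$, then in $\DT(\zZ)$ we have $\CT_j(\Eis B)\cong B$ and $\CT_m(\Eis B)=0$ for $m>j$. Moreover $\bD\Eis B=\Eis B'$ for some $B'$ of weight $-j-\eta(\lambda)$.
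\end{lem}

\begin{proof}
Let $E$ be a filtered sheaf. By Serre duality, $p^*\theta$ is a pull-back under $q$ exactly when $\theta$ preserves the filtration, and it is then the pull-back of $\mathrm{gr}\,\theta$. By (S2) and (S3), a point of $\Ssg(\Eis B)$ therefore has an invariant filtration whose associated graded lies in $\Ssg(B)$. If the point is in $\uU$, then by (\ref{eq:unique}) it is in $\sS$ and the associated graded is in $\zZ$. So $\Eis$ descends and has the stated support. The functor $\CT_j$ descends by Lemma~\ref{lem:chart}.

Apply Lemma~\ref{lem:funct}~(i) to $p$ and $q^*B$. The graded points of $\Filt$ over $\bigoplus E_i$ are the filtrations by graded subsheaves. The filtrations $E_1\subset E_1\oplus E_2\subset\cdots$ form an open and closed substack isomorphic to $\prod\overline{\fM}(v_i)$. On it $\CT(q^*B)=q_*q^*B$, which has leading term $B$ in weight $j$. Suppose that a term from another component had a point of $\zZ$ in its singular support. By (S1)--(S3) and Lemma~\ref{lem:chart}, that point would have a second invariant filtration of the same type. This contradicts (\ref{eq:unique}).

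Finally $p^!\oO$ is a shifted line bundle of weight $-\eta(\lambda)$, and is pulled back by $q$. The last assertion follows from Grothendieck duality.
\end{proof}

\begin{lem}\label{lem:width}
Let $z\in\zZ$, and let $\nu$ be a cocharacter of $\Aut(z)$ commuting with $\lambda$. In a chart for $(\nu,\lambda)$, let $B$ be a weight part of the restriction of $\pP_A$ to the $\nu$-fixed locus. Suppose that the support of $B$ contains $z$, and lies over $\sS$ near $z$. Then the highest and lowest $\lambda$-weights of $H^*(B|_z)$ differ by at least $\frac12|R^{\nu=0}|(\lambda)$.

In particular, if $\Ssg(A)$ contains $z$ and lies in $\sS$ near $z$, then
\begin{equation}\label{eq:width}
\ex_\lambda(A,z)+\ex_{-\lambda}(A,z)\ge0.
\end{equation}
\end{lem}

\begin{proof}
Give $\sS$ its usual structure as the classical stack of sheaves on $X$ with an HN filtration. Its tangent space at $z$ and the Lie algebra of $\Aut(z)$ have no negative $\lambda$-weights. So if $\Sigma$ is its preimage in the chart, then $(T_z\Sigma)^{\lambda<0}=\fg^{\lambda<0}$.

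The $\lambda$-repelling cell of $z$ in the $\nu$-fixed locus of $Y\times V^{\vee}$ is isomorphic to a representation of $\lambda$. Choose in it an invariant linear complement $\mathbb{A}$ to $\fg^{\nu=0,\lambda<0}$. The coordinates of $\mathbb{A}$ have positive weights. Their sum is $c=\frac12|R^{\nu=0}|(\lambda)$, since $R$ is self-dual. The potential vanishes on $\mathbb{A}$, and $z$ is isolated in $\mathbb{A}\cap\Sigma$. As the support of $B$ is invariant, $B|_{\mathbb{A}}$ is a $\Z/2$-graded complex of graded free modules with support $\{z\}$.

Split off the contractible summands. The remaining generators have weights between the lowest weight $j_0$ and the highest weight $j_1$ of $H^*(B|_z)$. The non-zero module $H^*(B|_{\mathbb{A}})$ thus has weights at least $j_0$. Up to shift, it is also the cohomology of $B|_{\mathbb{A}}$ tensored with the top local cohomology of $\oO_{\mathbb{A}}$ at $z$. So its weights are at most $j_1-c$, and $j_1-j_0\ge c$. For (\ref{eq:width}), take $\nu=0$ and use (\ref{eq:ex}).
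\end{proof}

\begin{prop}\label{prop:stratum}
Let $\gG\subset\DT(\uU)$ consist of the objects with $\ex_\lambda(A,z)<0$ and $\ex_{-\lambda}(A,z)\le0$ for all $z\in\zZ$. Then the restriction $\gG\to\DT(\uU\setminus\sS)$ is an equivalence.
\end{prop}

\begin{proof}
Put $m=m_b(\lambda)$, so that $m_b(-\lambda)=-m-\eta(\lambda)$. Let $\cC_{\ge}$ and $\cC_{<}$ be generated by the objects $\Eis B$, with $B$ of weight $\ge m$ and $<m$ respectively. Lemma~\ref{lem:eis} gives $\Hom(\cC_\ge,\gG)=\Hom(\cC_\ge,\cC_<)=0$. It also shows that $\bD\cC_<$ is generated by the $\Eis B'$ with $B'$ of weight $>m_b(-\lambda)$. With (\ref{eq:dual}) we get $\Hom(\gG,\cC_<)=0$.

For an object $A$, let $j$ be the maximum of $\deg_\lambda(A,z)$ over $\zZ$. Consider the counit $\Eis\CT_j(A)\to A$. Applying $\CT_j$ gives a split epimorphism between isomorphic objects of $\DT(\zZ)$. It is an isomorphism, since the fibers of Koszul duals are finite dimensional. So the cone of the counit has smaller $j$.

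After finitely many such steps, using objects of $\cC_\ge$, we reach $\ex_\lambda(A,z)<0$ on $\zZ$. Now do the same to $\bD A$ until $\ex_{-\lambda}(A,z)\le0$. This changes $A$ by objects of $\cC_<$, so the first inequality persists. We obtain a semiorthogonal decomposition
\[
\DT(\uU)=\langle\cC_<,\gG,\cC_\ge\rangle.
\]
The outer terms are supported on $\sS$. Every point of $\sS$ specializes to a point of $\zZ$, so by (\ref{eq:width}) no non-zero object of $\gG$ is supported on $\sS$. Thus the outer terms generate the kernel of the restriction.
\end{proof}

\subsection{The window theorem}
\begin{thm}\label{thm:window}
The restriction $\wW(a,b)\to\bT^{\C}_\beta(a,b)$ is an equivalence.
\end{thm}

\begin{proof}
The $\uU_\alpha$ are cofinal with the preimages of quasi-compact opens of $\fM$, so $D^b(\fM)=\lim_\alpha\DT(\uU_\alpha)$. It suffices to show that $\wW_{a,b}(\uU)\to\wW_{a,b}(\uU\setminus\sS)$ is an equivalence. The source lies in $\gG$. By Proposition~\ref{prop:stratum}, we must show that if $A\in\gG$ satisfies the conditions of Definition~\ref{def:cats} off $\sS$, then it satisfies them on $\sS$.

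Suppose that they fail at $(z,\nu)$. The HN filtration of $z$ is $\nu$-invariant. By semicontinuity we may pass to its associated graded, and assume that $z\in\zZ$ and that $\nu$ commutes with $\lambda$. For $0<\varepsilon\ll1$, use (\ref{eq:ex}) to define a piecewise linear function on $\mathbb{R}$,
\[
\phi(t)=\ex_{\nu+t\lambda}(A,z)+\varepsilon\,\ell_a(\nu+t\lambda).
\]
We have $\phi(0)>0$. Since $A\in\gG$ and $\ell_a(\lambda)>0$, it tends to $-\infty$ at both ends. So there is a break point $t_0$ at which $\phi$ is positive and its slope strictly decreases.

The break points are rational, finite in number and independent of $\varepsilon$. So the conditions fail at $(z,\nu')$, where $\nu'$ is a positive integral multiple of $\nu+t_0\lambda$. Restrict $\pP_A$ to the $\nu'$-fixed locus, and let $B$ be the part whose weight is the highest $\nu'$-weight in $\wt(A,z)$. By (\ref{eq:deg}), the conditions fail at all points of the support of $B$ near $z$. These points therefore lie over $\sS$.

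By (\ref{eq:ex}), the jump of the slope of $\phi$ at $t_0$ is the difference of the extreme $\lambda$-weights of $H^*(B|_z)$, minus $\frac12|R^{\nu'=0}|(\lambda)$. This is non-negative by Lemma~\ref{lem:width}, a contradiction.
\end{proof}

\subsection{The $\Z/2$-periodic version}\label{subsec:Z2}
Let $\fM_\epsilon=\fM\times\Spec\mathbb{C}[\epsilon]$ with $\deg\epsilon=-1$, so that $\Sing(\fM_\epsilon)=\nN\times\mathbb{A}^1$. Multiply every stack above by $\Spec\mathbb{C}[\epsilon]$ and every stratum by $\mathbb{A}^1$. In a chart this adds a summand of weight zero to $V$, and the proofs are unchanged. We obtain an equivalence $\wW_\epsilon(a,b)\simeq\lL_b(\nN^a\times\mathbb{A}^1)$.

Following~\cite[Definition~4.2]{T2}, we define $\bT_\beta^{\Z/2}(a,b)$ as the quotient of $\lL_b(\nN^a\times\mathbb{A}^1)$ by the objects with singular support in $\nN^a\times\{0\}$. Suppose that $A\in\wW_\epsilon(a,b)$ restricts to such an object. Then $\Ssg(A)\subset\nN\times\{0\}$: otherwise we could apply (\ref{eq:width}) on the first stratum for which $\sS\times\C$ meets $\Ssg(A)$. Hence
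\begin{equation}\label{eq:Z2}
\bT_\beta^{\Z/2}(a,b)\simeq\wW_\epsilon(a,b)/\{A:\Ssg(A)\subset\nN\times\{0\}\}.
\end{equation}

\section{Exterior powers of Hecke operators}
In this section, we construct the functors $\sH_N^\pm(L)$ and compute their effect on leading terms.

\subsection{The isospectral commuting stack}
Let $\fC_N$ be the stack of sheaves of length $N$ on $S$. Its reduced truncation is irreducible of dimension $N$. Let $\fF_N$ be the stack of such sheaves with a full flag whose graded pieces are given as $\oO_{x_i}\otimes\ell_i$, with $(x_i,\ell_i)\in S\times B\C$. It is a tower of total spaces of complexes of rank zero over $(S\times B\C)^N$. There is a projective morphism $\pi\colon\fF_N\to\fC_N\times S^N$.

Let $\xX_N$ be the normalization of the reduced truncation of $\fC_N$ in the $\fS_N$-cover given by ordering $N$ distinct points. It is finite over $\fC_N$ and maps equivariantly to $S^N$.

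\begin{thm}\emph{(Ginzburg~\cite[Theorem~1.3.4, Sections~3 and~4]{Gi})}\label{thm:Gi}
The stack $\xX_N$ is Cohen-Macaulay. The complex $R_N=\pi_*\oO_{\fF_N}$ is concentrated in degree zero, and is the push-forward of $\oO_{\xX_N}$.
\end{thm}

Ginzburg treats $S=\mathbb{A}^2$. There $\fF_N$ is the quotient by the Borel subgroup of the derived zero locus of the commutator $\mathfrak{b}\times\mathfrak{b}\to[\mathfrak{b},\mathfrak{b}]$. The assertions are \'etale local on $\fC_N$. They hold for any $S$, because a neighborhood of a finite subset has an \'etale map to $\mathbb{A}^2$ which is injective on that subset.

Thus $R_N$ is $\fS_N$-equivariant. For an equivariant perfect complex $M$ on $S^N$ and a line bundle $L$ on $S$, we define objects of $D^b(\fC_N)$ by
\[
K(M)=\bigl(\mathrm{pr}_*(R_N\otimes M)\bigr)^{\fS_N},\qquad
K_N^+(L)=K(L^{\boxtimes N}\otimes\sgn),\qquad K_N^-(L)=K(L^{\boxtimes N}).
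\]

\begin{lem}\label{lem:kernel}
(i) The Hall product $K(M)*K(M')$ is isomorphic to $K(\Ind(M\boxtimes M'))$, and hence to $K(M')*K(M)$.

(ii) On the component $\prod_i\fC_{N_i}$ of $\Grad(\fC_N)$, the object $\CT(K_N^\pm(L))$ has leading term $\boxtimes_iK_{N_i}^\pm(L)$ in weight zero.

(iii) Let $F$ be a pure sheaf with support $C$. Tensoring with the line bundle $T\mapsto\det\RHom(T,F)^{-1}$ sends $K_N^\pm(L)$ to $K_N^\pm(L(-C))$.

(iv) Let $D\subset S$ be a smooth connected curve. Then $K((L|_D)^{\boxtimes N}\otimes\sgn)$ is the push-forward of a line bundle on the smooth stack $\fC_N(D)$ of sheaves of length $N$ on $D$. This line bundle has weight zero at all graded points.
\end{lem}

\begin{proof}
(i) By base change for flags, the Hall product of $R_N$ and $R_{N'}$ over $S^N\times S^{N'}$ is $R_{N+N'}$. This isomorphism is $\fS_N\times\fS_{N'}$-equivariant where the points are distinct. It is then equivariant everywhere, because $\xX_{N+N'}$ is integral. Tensor with $M\boxtimes M'$ and take invariants.

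(ii) The object $K_N^\pm(L)$ is a summand of the push-forward of $L^{\boxtimes N}$ from $\fF_N$. The part of $\Grad(\fF_N)$ over $\prod\fC_{N_i}$ is a union of copies of $\prod\fF_{N_i}$. Apply Lemma~\ref{lem:funct}~(ii) along the tower, and then Lemma~\ref{lem:funct}~(i). The determinants which occur are trivial, since $\RHom(\oO_x,\oO_{x'})$ is supported in codimension two on $S\times S$.

We find a leading term in weight zero which is a summand of an extension of copies of $\boxtimes_i\mathrm{pr}_*(R_{N_i}\otimes L^{\boxtimes N_i})$. So it is a maximal Cohen-Macaulay sheaf, and so is $\boxtimes_iK^\pm_{N_i}(L)$. Where the summands have disjoint supports, $q$ is an isomorphism and $p$ is \'etale, and the two sheaves agree by definition. The complement has codimension two, so they agree everywhere.

(iii) We have $\det\RHom(\oO_x\otimes\ell,F)=\oO(C)|_x$. So the line bundle pulls back to $\oO(-C)^{\boxtimes N}$ on $\fF_N$, and hence on $\xX_N$. This identification is equivariant at distinct points, where no signs occur because the complexes have rank zero. It is therefore equivariant everywhere.

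(iv) We may take $S=\mathbb{A}^2$ and $D=\{y=0\}$. Consider the commuting pairs $(x,y)$ with $y$ nilpotent of a given Jordan type $\mu$. They form a vector bundle of total dimension $N^2$ over the orbit of $y$. Their closures are the irreducible components of the locus where $y$ is nilpotent, which thus has pure codimension $N$ in the commuting variety. By Theorem~\ref{thm:Gi}, the coordinates $y_1,\dots,y_N$ form a regular sequence on $\xX_N$. Our object is the sign part of the quotient. So it is a Cohen-Macaulay sheaf supported on a union of these components.

The component of type $\mu$ contains $\bigoplus_i\oO/(x-c_i,y^{\mu_i})$ with distinct $c_i$. Near a summand of length $m$, which is cyclic under $y$, the characteristic polynomial of $y$ is a smooth map $t_0(\fC_m)\to\Sym^m\mathbb{A}^1$. There $\xX_m$ is the base change of $\mathbb{A}^m\to\Sym^m\mathbb{A}^1$. So $\fS_m$ acts trivially on the quotient by $y_1,\dots,y_m$, and the sign part vanishes if $m\ge2$.

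Only the component $y=0$, which is $\fC_N(D)$, remains. Along it the sheaf has generic length one. Being Cohen-Macaulay, it is a line bundle on this smooth stack. Its weights vanish at distinct points, and every component of $\Grad(\fC_N(D))$ contains such a point.
\end{proof}

\subsection{Hecke operators}
Let $\fH_N$ be the stack of exact sequences $0\to F\to E\to T\to0$, with $E$ pure of class $\beta$ and $T$ of length $N$. We have
\[
\fM(\beta)\times\fC_N\xleftarrow{\ q_N\ }\fH_N\xrightarrow{\ p_N\ }\fM(\beta).
\]
The map $p_N$, which gives $E$, is projective. The map $q_N$, which gives $(F,T)$, is open in the total space of $\RHom(T,F)[1]$. A kernel $K\in D^b(\fC_N)$ defines the functor $A\mapsto p_{N*}q_N^*(A\boxtimes K)$. It preserves $D^b$ and extends to a continuous functor on quasi-coherent complexes. By base change, Hall products of kernels give compositions of functors. We denote by
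\[
\sH_N^\pm(L)\colon D^b(\fM(\beta,\chi))\to D^b(\fM(\beta,\chi+N))
\]
the functor with kernel $K_N^\pm(L)$, and put $e(L)=\sH_1^\pm(L)$. By Lemma~\ref{lem:kernel}~(i), all these functors commute up to isomorphism, and $\sH_N^\pm(L)$ is a direct summand of $e(L)^N$.

The functor $e(L)$ is given by the correspondence $\fH=\fH_1\times_{\fC_1}(S\times B\C)$. Over $(E,x,\ell)$, it is the complement of the zero section in the total space of $\RHom(E,\oO_x\otimes\ell)$. Over $(F,x,\ell)$, it is the complement of the zero section in that of $\RHom(\oO_x\otimes\ell,F)[1]$. Both complexes have rank zero and amplitude $[0,1]$. So both projections to $\fM(\beta)$ are projective and quasi-smooth, and $e(L)$ has a right adjoint $e(L)^R$ on $D^b$.

Fix $\beta=\beta_1+\dots+\beta_k$ and $\nu_1>\dots>\nu_k$. Let $\mathfrak{G}\subset\Grad(\fM(\beta))$ be either $\prod_i\fM(\beta_i)$ or its open substack where each factor has integral support. Note that $\mathfrak{G}$ includes all values of the $\chi_i$.

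\begin{lem}\label{lem:hecke}
Suppose that $\CT(A)$ has leading term $A'$ in weight $m$ on $\mathfrak{G}$.

(i) The constant terms of $e(L)A$ and $e(L)^RA$ have no weights above $m$ on $\mathfrak{G}$.

(ii) On $\mathfrak{G}$, the object $\CT_m(\sH_N^\pm(L)A)$ is locally an extension of the objects
\begin{equation}\label{eq:terms}
\Bigl(\prod_ip_{N_i}\Bigr)_*\Bigl(\prod_iq_{N_i}\Bigr)^*
\Bigl(\bigl(A'\boxtimes\boxtimes_iK_{N_i}^\pm(L)\bigr)\otimes\bigotimes_{i<j}\det\RHom(T_i,F_j)^{-1}\Bigr)
\end{equation}
for $N_1+\dots+N_k=N$.
\end{lem}

\begin{proof}
Over $\prod\fM(\beta_i)$, the stack $\Grad(\fH_N)$ is the union of the products $\prod\fH_{N_i}$. These correspondences preserve the support of each factor. The negative weight part of $\RHom(T,F)[1]$ is $\bigoplus_{i<j}\RHom(T_i,F_j)[1]$, and each summand has rank zero. Lemmas~\ref{lem:funct} and~\ref{lem:kernel}~(ii) give (ii) and the assertion on $e(L)$. The same argument applies to $e(L)^R$, with $\fH$ read in the opposite direction. The relative dualizing complex has weight zero, again because all the ranks vanish.
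\end{proof}

In particular $\sH_N^\pm(L)$ and $e(L)^R$ preserve the family of categories $\lL_b(\beta,\chi)$, $\chi\in\Z$.

We will use the following criterion for the vanishing of (\ref{eq:terms}). Fix $i$, and apply the $i$-th correspondence first, treating $(F_j,T_j)_{j\ne i}$ as parameters. The result is coherent, so it vanishes if its fibers over all closed points of the parameter stack vanish. By base change and Lemma~\ref{lem:kernel}~(iii), such a fiber is
\begin{equation}\label{eq:slice}
\sH^\pm_{N_i}\bigl(L(-C_{>i})\bigr)\bigl(A'|_{\fM(\beta_i)\times\{(F_j)_{j\ne i}\}}\otimes\Delta_i\bigr).
\end{equation}
Here $C_{>i}$ is the support of $\bigoplus_{j>i}F_j$. The line bundle $\Delta_i$ has weight zero, and is trivial for $i=1$.

\section{The vanishing theorem}
In this section, we prove the vanishing of $\sH_N^\pm(L)$ for large $N$, first over integral curves and then in general.

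\subsection{Integral curves}\label{subsec:integral}
Let $C\subset S$ be an integral curve of class $\beta$ and arithmetic genus $g$, with a smooth point $x_0$. Let $\overline{J}$ be its compactified Jacobian of degree zero. Let $S^{[m]}\xleftarrow{\psi}X_m\xrightarrow{\rho}S^m$ be the isospectral Hilbert scheme. We use the following results.
\begin{enumerate}
\item[(H)] The map $\psi$ is finite and flat, and the map $X_m\times_{S^{[m]}}S^{[m,m+1]}\to X_{m+1}$ has derived push-forward of $\oO$ equal to $\oO$ \cite[Theorem~3.1 and its proof]{Ha}. These statements are \'etale local on $S$. The functor $\Psi_m=(\psi_*\rho^*(-))^{\fS_m}\colon D^b_{\fS_m}(S^m)\to D^b(S^{[m]})$ is an equivalence~\cite{BKR,Ha}; see~\cite{Kr} for this direction.
\item[(A)] There is a flat family of Cohen-Macaulay sheaves $\overline{P}_G$ of rank one on $\overline{J}$, indexed by $G\in\overline{J}$. Its Fourier-Mukai transform is an equivalence, whose inverse has the dual kernel up to shift. For $m\gg0$, the pull-back of $\overline{P}_G$ to $C^{[m]}\subset S^{[m]}$ under $Z\mapsto I_Z^{\vee}(-mx_0)$ is
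\[
Q_m(G)=\Psi_m(G^{\boxtimes m}\otimes\sgn)\otimes(\det\oO^{[m]})^{-1}.
\]
See~\cite[Theorems~A, C and Section~4.1]{Ar}.
\end{enumerate}

\begin{prop}\label{prop:integral}
Let $w\in\Z$ and $n=\kappa(\beta)-w+L\cdot\beta$. Suppose that $N>\pm n\ge g$. Let $A$ be a bounded above complex of weight $w$ with coherent cohomologies, on the open part of $\fM(\beta,\chi)$ where the support is integral. Then $\sH_N^\pm(L)A=0$.
\end{prop}

\begin{proof}
We show that the fibers at sheaves with support $C$ vanish. Let $\jJ$ be the classical stack of torsion free sheaves of rank one on $C$. Let $P_G$ be the pull-back of $\overline{P}_G$ to $\jJ$ under $F\mapsto F^{\vee}(\deg F\cdot x_0)$, tensored with $(F|_{x_0})^{\otimes w}$. It has weight $w$. Write $e$ for the pull-push along $\fH$ with values on $\fM(\beta)\times S$, so that the point is not integrated out.

\emph{Step 1. We have $e(P_G)\cong P_G\boxtimes G'$, where $G'=G(-wx_0)$.}
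For $m\gg0$, the map $Z\mapsto I_Z\subset\oO_C$ makes $C^{[m]}$ a smooth cover of a component of $\jJ$, and a projective bundle over its coarse space. The classical stack of inclusions $F\subset E$ of colength one in $\jJ$ pulls back to $C^{[m,m+1]}$. This has the expected dimension $m+1$ by~\cite[Section~4]{Re}. So that classical stack is the derived preimage of $\jJ$ under either projection from $\fH$. Likewise $C^{[m,m+1]}$ is the derived preimage of $C^{[m+1]}$ in $S^{[m,m+1]}$.

On the stack of inclusions, $F|_{x_0}=E|_{x_0}\otimes\oO_C(-x_0)|_x$. So we may assume $w=0$. After translating by a multiple of $x_0$, we may check the claim on $C^{[m]}\times S$.

Let $u\colon S^{[m,m+1]}\to S^{[m]}\times S$ and $v\colon S^{[m,m+1]}\to S^{[m+1]}$ be the projections. By (H), $v_*u^*\circ(\Psi_m\times\mathrm{id})\cong\Psi_{m+1}\circ\Ind$. Taking right adjoints gives
\[
u_*v^!\circ\Psi_{m+1}\cong(\Psi_m\times\mathrm{id})\circ\mathrm{Res}.
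\]
The map $u$ is the blow-up of the universal subscheme. The dualizing sheaf of $v$ is the line bundle of the exceptional divisor, namely $\det\oO^{[m]}\otimes(\det\oO^{[m+1]})^{-1}$. Hence $u_*v^*Q_{m+1}(G)\cong Q_m(G)\boxtimes G$. This is an isomorphism of sheaves, so it holds on $C^{[m]}\times S$, as required.

\emph{Step 2. We have $\sH_N^\pm(L)P_G=0$.}
Iterating Step~1 gives $e^N(P_G)\cong P_G\boxtimes(G')^{\boxtimes N}$. The left side is $\fS_N$-equivariant through $R_N$, and the right side through permutations. This sheaf is simple on each component, so the two structures differ by a character.

Where $E$ is a line bundle and the $x_i$ are smooth points of $C$, the left side is the line bundle with fibers $P_G|_{E(-\sum x_i)}$. Its equivariant structure is the evident one for distinct $x_i$, and hence on this whole open set. So for both structures a transposition acts trivially on the fibers along its fixed locus, and the character is trivial. Therefore
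\[
\sH_N^+(L)P_G\cong P_G\otimes\textstyle\bigwedge^N\RG(G'\otimes L),\qquad
\sH_N^-(L)P_G\cong P_G\otimes\Sym^N\RG(G'\otimes L).
\]
We have $\chi(G'\otimes L)=n$. If $n\ge g$, the complex $\RG(G'\otimes L)$ is $\mathbb{C}^n$. If $n\le-g$, it is $\mathbb{C}^{-n}[-1]$. In both cases the relevant power vanishes.

\emph{Step 3.}
The fiber of $\sH_N^\pm(L)A$ at $E\in\jJ$ is $\RG(A\otimes K_E)$. Here $K_E$ is the weight $-w$ part of the push-forward of $K_N^\pm(L)$ from the derived Quot scheme of $E$. This Quot scheme is proper over the rigidified moduli space of sheaves with integral support. So $K_E$ is bounded above, with coherent cohomologies supported on $\jJ$.

By Step~2, the Fourier-Mukai transform of $K_E|_{\jJ}$ has zero fibers. The transform and its inverse have finite amplitude, so $K_E|_{\jJ}=0$. Then $K_E=0$ by Nakayama's lemma.
\end{proof}

\subsection{A lower bound for highest weights}
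For a decomposition $\beta_\bullet=(\beta_1,\dots,\beta_k)$ of $\beta$, take $\nu=(k,k-1,\dots,1)$. Let $h(A,\beta_\bullet)$ be the supremum of $\deg_\nu(A,(E,0))$ over all $E=\bigoplus E_i$ such that $E_i$ has integral support of class $\beta_i$. For $A\in\lL_b(\beta,\chi)$ it is an integer or $-\infty$.

\begin{lem}\label{lem:lower}
There is a constant $c$, depending only on $S$, $\beta$ and $b$, such that every non-zero $A\in\lL_b(\beta,\chi)$ satisfies $h(A,\beta_\bullet)\ge-c$ for some $\beta_\bullet$.
\end{lem}

\begin{proof}
Use the HN stratification for the slope $\chi(E)/(H\cdot[E])$, and take the first stratum which meets $\Ssg(A)$. Then $\Ssg(A)$ contains a point $z=\bigoplus_i(E_i,\theta_i)$ of the corresponding $\zZ$. By (\ref{eq:width}) and the definition of $\lL_b$, we have $\ex_\lambda(A,z)=0$. For the semistable stratum the same holds with one summand and $\lambda=0$.

Up to twists by $H$, the semistable sheaves on $X$ whose class is a summand of $\beta$ form a bounded family. Every pure sheaf on $S$ has a filtration by pure sheaves with integral support. By noetherian induction, such filtrations can be chosen within a bounded family. So each $E_i$ has one whose graded pieces $E_{ij}$ have $\sum_{j,j'}\ext^2(E_{ij},E_{ij'})\le c_0$, for a constant $c_0$ depending only on $S$ and $\beta$.

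Let $E'=\bigoplus E_{ij}$, ordered lexicographically. By semicontinuity $\ex_\lambda(A,(E',0))=0$. In a minimal chart, choose $\mu\in\wt(A,(E',0))$ which maximizes $\langle\lambda,\mu\rangle$. For a set $I$ of indices $(i,j)$, let $E_I$ be the corresponding summand and $1_I$ the cocharacter which scales it. Put
\[
t_I=\langle1_I,\mu\rangle-\ext^2(E_I,E_{I^c}),\qquad c_I=\kappa([E_I])-b\cdot[E_I].
\]
By (\ref{eq:deg}), the condition $\ex_{1_I}\le0$ gives $t_I\le c_I$ for every $I$. Let $I_i$ be the union of the first $i$ blocks. Modulo scalars, $\lambda$ is a positive combination of the $1_{I_i}$. So $\ex_\lambda=0$ gives $t_{I_i}=c_{I_i}$ for all $i$.

Now split the $i$-th block as $J\sqcup J'$. Then
\[
t_{I_{i-1}\cup J}+t_{I_{i-1}\cup J'}=t_{I_{i-1}}+t_{I_i}-\ext^2(E_J,E_{J'})-\ext^2(E_{J'},E_J).
\]
Hence $t_{I_{i-1}\cup J}\ge c_{I_{i-1}}+c_{I_i}-c_{I_{i-1}\cup J'}-c_0$. Thus $t_I$ is uniformly bounded below for every initial segment $I$. The partial sums of the ordered weight $\mu+\gamma$ are the numbers $t_I-[E_I]\cdot[E_{I^c}]$ for initial segments $I$. The lemma follows from (\ref{eq:ordered}).
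\end{proof}

\subsection{The general case}
\begin{thm}\label{thm:vanish}
There is a constant $c'$, depending only on $S$, $\beta$ and $b$, with the following property. Suppose that $\pm L\cdot\beta'\ge c'$ for all summands $\beta'$ of $\beta$, and that $N>\pm(b+L)\cdot\beta$. Then $\sH_N^\pm(L)$ is zero on $\lL_b(\beta,\chi)$ for all $\chi$.
\end{thm}

\begin{proof}
Write $\sH=\sH_N^\pm(L)$, and let $c$ be as in Lemma~\ref{lem:lower}. We first show that, for $A\in\lL_b$ and an integer $m\ge-c$,
\begin{equation}\label{eq:drop}
h(A,\beta_\bullet)\le m\quad\Longrightarrow\quad h(\sH A,\beta_\bullet)<m.
\end{equation}
Over integral supports, decompose $A'=\CT_m(A)$ according to the weights $(w_1,\dots,w_k)$ of the scalars in the $k$ factors. By Lemma~\ref{lem:chart}, each tuple which occurs is an ordered weight of $A$. Its partial sums are bounded above because $A\in\lL_b$, and they add up to $m\ge-c$. So the tuples range over a finite set which depends only on $S$, $\beta$ and $b$.

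For such a tuple, put
\[
n_i=\kappa(\beta_i)-w_i+(L-\beta_{>i})\cdot\beta_i.
\]
Choose $c'$ so large that $\pm n_i\ge1-\kappa(\beta_i)$ for all $\beta_\bullet$, all tuples and all $i$. As $\sum w_i=\kappa(\beta)-b\cdot\beta$, we have $\sum n_i=(b+L)\cdot\beta$. So in each term (\ref{eq:terms}) there is an $i$ with $N_i>\pm n_i$. For this $i$, the objects (\ref{eq:slice}) vanish by Proposition~\ref{prop:integral}. This proves (\ref{eq:drop}).

Suppose that $B=\sH A$ is non-zero. It lies in $\lL_b$, so by Lemma~\ref{lem:lower} we have $m=h(B,\beta_\bullet)\ge-c$ for some $\beta_\bullet$. Let $\mathsf{E}=e(L)^N$. Since $\sH$ is a summand of $\mathsf{E}$, the triangle identity shows that the composition
\[
B\to\sH\,\mathsf{E}^R\mathsf{E}A\to\sH\,\mathsf{E}^RB\to\mathsf{E}\,\mathsf{E}^RB\to B
\]
is the identity. So $B$ is a summand of $\sH(\mathsf{E}^RB)$. By Lemma~\ref{lem:hecke}~(i), the object $\mathsf{E}^RB$ lies in $\lL_b$ and $h(\mathsf{E}^RB,\beta_\bullet)\le m$. Then (\ref{eq:drop}) gives $h(B,\beta_\bullet)<m$, a contradiction.
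\end{proof}

\section{Duality of DT categories for local surfaces}
In this section, we show that the top exterior power is invertible, and deduce the results stated in the introduction.

\subsection{The top exterior power}
Fix $\beta$ and $b$. For $r\gg0$, put
\[
L_\pm=\oO_S(\pm rH),\qquad n_\pm=\pm(b+L_\pm)\cdot\beta,\qquad \mathsf{U}_\pm=\sH^\pm_{n_\pm}(L_\pm).
\]

\begin{lem}\label{lem:strict}
The functor $\mathsf{U}_\pm$ sends $\wW(a,b)$ to $\wW(a\pm(b+L_\pm),b)$ for every $a$.
\end{lem}

\begin{proof}
Let $A\in\wW(a,b)$. We know that $\mathsf{U}_\pm A\in\lL_b$. Take $\beta=\beta_1+\beta_2$ and $\nu=(1,0)$. We may assume that $m=m_b(\nu)$ is an integer. We must show that $\CT_m(\mathsf{U}_\pm A)$ lives on the components with $\chi_1\le(a\pm(b+L_\pm))\cdot\beta_1$. The object $A'=\CT_m(A)$ lives on those with $\chi_1\le a\cdot\beta_1$. So it suffices to show that (\ref{eq:terms}) vanishes when $N_1>\pm(b+L_\pm)\cdot\beta_1$.

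Fix $F_2\in\fM(\beta_2)$ with support $C_2$, and a chart $\fU_2\subset Y_2$ at it. Then $\Omega=\fU_2\times_{Y_2}\{y\}$ is the spectrum of an exterior algebra, and is quasi-smooth over $\fM(\beta_2)$. Let $A''\in D^b(\fM(\beta_1))$ be the push-forward of $A'|_{\fM(\beta_1)\times\Omega}$.

We claim that $A''$ lies in $\lL_{b+\beta_2}$ on each component. Its weight is $m=\kappa(\beta_1)-(b+\beta_2)\cdot\beta_1$, as required. Let $F_1=F'\oplus F''$, with classes $\beta'$ and $\beta''$. In a product chart, $A''$ and $A'$ have the same fiber. By Lemma~\ref{lem:chart}, the degree of $A''$ for the cocharacter scaling $F'$ is thus the first entry of an ordered weight of $A$ at $F'\oplus F''\oplus F_2$, or is $-\infty$. So it is at most $\kappa(\beta')-(b+\beta_2+\beta'')\cdot\beta'$. This proves the claim.

As $r\gg0$, Theorem~\ref{thm:vanish} for $(\beta_1,b+\beta_2)$ shows that $\sH^\pm_{N_1}(L_\pm(-C_2))$ kills $A''$. Resolving $\mathbb{C}$ over $\oO_\Omega$, we see that $A'|_{\fM(\beta_1)\times\{F_2\}}$ is a colimit of extensions of shifts of $A''$. Hence (\ref{eq:slice}) vanishes for $i=1$.
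\end{proof}

\begin{prop}\label{prop:invert}
The functor $\mathsf{U}_+\colon\wW(a,b)\to\wW(a+b+L_+,b)$ is an equivalence.
\end{prop}

\begin{proof}
Choose a smooth connected curve $D\in|2rH|$. Since $r\gg0$, it is not a component of any curve of class $\beta$. Put $d=D\cdot\beta=n_++n_-$, and let $\mathsf{J}$ be the functor with kernel $K((L_+|_D)^{\boxtimes d}\otimes\sgn)$.

By Lemma~\ref{lem:kernel}~(iv), $\mathsf{J}$ is given by a line bundle on $\fH_d\times_{\fC_d}\fC_d(D)$. This derived stack classifies $E$ with a surjection from $E|_D$ to a sheaf of length $d$ on $D$. The derived restriction $E|_D$ is itself a sheaf of length $d$. So the surjection is an isomorphism and $F=E(-D)$. Hence $\mathsf{J}$ is the pull-back under $E\mapsto E(-D)$, tensored with a line bundle of weight zero at all graded points. It is an equivalence $\wW(a,b)\to\wW(a+D,b)$.

The resolution $L_-\to L_+$ of $L_+|_D$ gives an equivariant resolution of $(L_+|_D)^{\boxtimes d}\otimes\sgn$. Its term in degree $-j$ is
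\[
\Ind_{\fS_{d-j}\times\fS_j}^{\fS_d}\bigl((L_+^{\boxtimes(d-j)}\otimes\sgn)\boxtimes L_-^{\boxtimes j}\bigr).
\]
By Lemma~\ref{lem:kernel}~(i), $\mathsf{J}$ is therefore an extension of the functors $\sH^+_{d-j}(L_+)\sH^-_j(L_-)[j]$ for $0\le j\le d$. By Theorem~\ref{thm:vanish}, they vanish on $\lL_b$ unless $j\le n_-$ and $d-j\le n_+$. This forces $j=n_-$. So on $\lL_b$ we have
\[
\mathsf{U}_+\mathsf{U}_-\cong\mathsf{U}_-\mathsf{U}_+\cong\mathsf{J}[-n_-].
\]
With Lemma~\ref{lem:strict}, this gives a left and a right inverse to $\mathsf{U}_+$.
\end{proof}

\subsection{The duality}
\begin{thm}\label{thm:main}
For $\star\in\{\C,\Z/2\}$, the category $\bT^\star_\beta(a,b)$ depends up to equivalence only on the orbit of $(a,b)$ under $\mathrm{SL}_2(\Z)\ltimes\Num(S)^2$.
\end{thm}

\begin{proof}
Tensoring sheaves with a line bundle $L$ gives $\bT^\star_\beta(a,b)\simeq\bT^\star_\beta(a+L,b)$. At a graded point of $\nN^a$, the line bundle $\det\RG(E\otimes L)^{-1}$ has weight $-\sum\nu_i(a+L)\cdot\beta_i$. Tensoring with it gives $\bT^\star_\beta(a,b)\simeq\bT^\star_\beta(a,a+b+L)$. These transformations and $(a,b)\mapsto(a+b,b)$ generate the group. So it remains to prove
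\[
\bT^\star_\beta(a,b)\simeq\bT^\star_\beta(a+b+L_+,b).
\]
For $\star=\C$ this is Theorem~\ref{thm:window} combined with Proposition~\ref{prop:invert}.

For $\star=\Z/2$, let the same kernels act on $D^b(\fM_\epsilon)$. The push-forward to $\fM$ is conservative, and commutes with $\CT$ and with the Hecke operators. So Theorem~\ref{thm:vanish} and Lemma~\ref{lem:strict} hold for $\fM_\epsilon$, and hence so does Proposition~\ref{prop:invert}. By (S2) and (S3), the functors $\mathsf{U}_\pm$ and $\mathsf{J}^{\pm1}$ preserve the objects with singular support in $\nN\times\{0\}$. We conclude by (\ref{eq:Z2}).
\end{proof}

\subsection{Categorical $\chi$-independence}
Let $(\beta,\chi)$ be primitive in $\Num(S)\oplus\Z$, and let $\sigma$ be generic, so that semistable sheaves are stable. The semistable stack is then a $\C$-gerbe over $M_X^\sigma(\beta,\chi)$. We denote by $\DT^\star(M_X^\sigma(\beta,\chi))_w$ the weight $w$ part of its DT category. The weight zero part is the DT category of the rigidification, which is the category $\DT^\star(M_X^\sigma(\beta,\chi))$ of~\cite{T1,T2}. Thus Theorem~\ref{intro:chi} is a special case of the following result.

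\begin{thm}\label{thm:chi}
Let $(\beta,\chi)$ and $(\beta,\chi')$ be primitive, and let $\sigma,\sigma'$ be generic. Suppose that
\[
\gcd(\chi,\ \kappa(\beta)-w,\ d_\beta)=\gcd(\chi',\ \kappa(\beta)-w',\ d_\beta).
\]
Then $\DT^\star(M_X^\sigma(\beta,\chi))_w\simeq\DT^\star(M_X^{\sigma'}(\beta,\chi'))_{w'}$ for $\star\in\{\C,\Z/2\}$.
\end{thm}

\begin{proof}
Put $u=\kappa(\beta)-w$ and $u'=\kappa(\beta)-w'$. The left side is $\bT^\star_\beta(a,b)$, where $a$ corresponds to $\sigma$ and $b$ is any class with $b\cdot\beta=u$. Call a real class \emph{general} if its product with each summand $\beta'\ne\beta$ is not an integer. If $(\beta,j)$ is primitive, the general classes are open and dense among those whose product with $\beta$ is $j$. For general $a$ there are no strictly semistable sheaves.

We first show that the category is the same for all $a$ without strictly semistable sheaves. Tensoring with a power of $\det\RG(E)$ changes $u$ by a multiple of $\chi$. So we may assume for this step that $(\beta,u)$ is primitive and $b$ is general. Then $m_b(1,0)$ is never an integer, so $\wW(a,b)=\lL_b(\beta,\chi)$ is independent of $a$. The same holds for $\wW_\epsilon(a,b)$. Now apply Theorem~\ref{thm:window} and (\ref{eq:Z2}).

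The orbits of $\mathrm{SL}_2(\Z)$ on $(\Z/d_\beta)^2$ are classified by the greatest common divisor with $d_\beta$. So some element of $\mathrm{SL}_2(\Z)\ltimes\Num(S)^2$ maps the affine space of pairs $(a,b)$ with $(a\cdot\beta,b\cdot\beta)=(\chi,u)$ isomorphically onto the one for $(\chi',u')$. Choose $(a,b)$, with image $(a',b')$, such that both $a$ and $a'$ are general. Theorem~\ref{thm:main} gives $\bT^\star_\beta(a,b)\simeq\bT^\star_\beta(a',b')$, which is the required equivalence.
\end{proof}

\end{document}
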